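# Sequences of Kapustin–Witten solutions with knot singularities, for any structure group and any colours

Claude

*Autonomous unpublished manuscript*

ABSTRACT: This paper proves a compactness theorem for solutions of the Kapustin–Witten equations on $(0,\infty)\times Y$ with a Nahm pole and a knot singularity along a link. The structure group, the link and its colours are arbitrary. If $Y$ has positive Ricci curvature, the Higgs field obeys an a priori bound $t|a|\le\Lambda$. Every scaling limit along the link is $\mathbb R$-invariant, and is either a model solution or an instanton that lowers the colour. For minuscule colours no such instanton occurs, so sequences of solutions subconverge with uniform control at the boundary and at the link.

## 1. Introduction

Witten [W] proposed that the coloured Jones polynomials, and their analogs for other groups, count solutions of the Kapustin–Witten equations on $(0,\infty)\times Y$ with a singularity at $t=0$ dictated by a link. Mazzeo and Witten [MW1, MW2] proved that this boundary problem is elliptic (with a link, in rank one). A count also needs compactness. Taubes [T1] proved a compactness theorem for $SU(2)$ with no link; see also [LT], and see [HM3] for product links in $S^1\times\Sigma$.

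With a link present, Taubes [T2] identified the issue to be the scaling limits along the link, and he asked whether Witten's model solutions are the only ones. He showed that an $\mathbb R$-invariant $SU(2)$ solution obeying certain asymptotic constraints is either a model or an "instanton" joining two models. Such instantons exist [T3, D]. His work leaves open whether scaling limits exist, whether they are $\mathbb R$-invariant, and whether they obey his constraints. This paper answers all three questions affirmatively, extends the dichotomy to every group, and deduces compactness.

### a) The equations

Let $G$ be a compact, connected, semisimple Lie group. Only the adjoint bundle matters, so take the center to be trivial. Let $Y$ be a closed, oriented Riemannian 3-manifold, and give $X=(0,\infty)\times Y$ the product metric. Latin indices refer to an oriented orthonormal frame for $Y$ and are summed when repeated.

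Let $A$ be a connection on a principal $G$-bundle over $X$, with curvature $F=dt\wedge E+*B$. Let $a$ be an adjoint-valued 1-form with no $dt$ component, and set $N=*(a\wedge a)$, so that $N_1=[a_2,a_3]$. The equations are

$$E=*d_Aa,\qquad \nabla_ta=B-N,\qquad d_A*a=0. \tag{1.1}$$

Here $\nabla$ is defined by $A$ and the Levi-Civita connection, and $\nabla^\perp$ denotes its part along $Y$. Write $\varphi=a_1-ia_2$. A solution on $(0,\infty)\times\mathbb C\times\mathbb R$ is *$\mathbb R$-invariant* if $\iota_{\partial_3}F=0$ and $\nabla_3a=0$.

A *principal triple* is a triple $\rho$ in $\mathfrak g$ with $[\rho_2,\rho_3]=\rho_1$ and cyclically, and with $\rho_1-i\rho_2$ a regular nilpotent. These triples form a single $G$-orbit $\mathcal P$. They obey $\langle\rho_i,\rho_j\rangle=\nu\delta_{ij}$ for a constant $\nu$.

### b) The boundary conditions

A *colour* is a dominant coweight $\lambda$. Write $\mu\le\lambda$ when $\lambda-\mu$ is a sum of positive coroots. A colour is *minuscule* if no other colour is smaller. For $SO(3)$ the colours are the integers $m\ge0$, and the colour $m=1$ of the Jones polynomial is minuscule. For $PU(n)$, every fundamental coweight is minuscule.

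The *model* of colour $\lambda$ is an $\mathbb R$-invariant solution $(A^\lambda,a^\lambda)$ with these properties:

- It is invariant up to gauge under rescalings and under rotations of $\mathbb C$.
- $A^\lambda$ and $a^\lambda_3$ lie in a Cartan subalgebra, and $\varphi=\sum_ie^{w_i}z^{\langle\alpha_i,\lambda\rangle}\mathfrak f_i$. Here the $\mathfrak f_i$ are the negative simple root vectors and the $w_i$ are real.
- In a suitable gauge where $t<|z|$, both $ta^\lambda-\rho$ and $|z|A^\lambda$ are smooth functions of $(t/|z|,\arg z)$ that vanish to second order at $t=0$.

The rank one models are Witten's. For higher rank see [Mi] and [HM2].

Let $L\subset Y$ be a link with a colour on each component. Given a local frame $\{e_i\}$, let $\vartheta^k$ be the Levi-Civita connection forms, normalized so that $\vartheta^k\rho_k$ makes $\rho_ie^i$ covariantly constant. Define reference pairs as follows.

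- Near a point off $L$, set $(A^0,a^0)=(\vartheta^k\rho_k,\ t^{-1}\rho_ie^i)$ and $x=1$.
- Near a point of $L$, take Fermi coordinates $(z,s)$ from a parallel normal frame, with $s$ the arc length. Transport the coordinate frame from $L$ along normal geodesics, so that $e_3$ is tangent to $L$. Set $(A^0,a^0)=(A^\lambda+t\vartheta^ka^\lambda_k,\ a_i^\lambda e^i)$ and $x=(t^2+|z|^2)^{1/2}$.

**Definition 1.1**: *A solution of (1.1) is a Nahm pole solution for $L$ if each point of $\{0\}\times Y$ has a neighborhood and a gauge in which $A=A^0+b_t\,dt+b$ and $a=a^0+v$, with*

$$\begin{aligned}|v|+|b_t|+x|\nabla^\perp v|+x|\nabla^\perp b_t|&\le Cx^{\gamma-1}(t/x)^{\theta},\\ |b|+x|\nabla^\perp b|+t|\nabla_tb|&\le Cx^{\gamma-1}(t/x)^{1+\theta}.\end{aligned}\tag{1.2}$$

*The numbers $\gamma\in(\frac12,1]$, $\theta\in(0,1]$ and $C$ may depend on the solution.*

These rates are modeled on the known regularity theory. Off $L$, the corrections to $a^0$ and $A^0$ have orders $t$ and $t^2$ up to logarithms [MW1, H]. Along $L$, in rank one, there are no indicial roots in $[-1,0)$ [MW2].

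### c) The theorems

Fix the coloured link $L$. Let $\{g_n\}$ be metrics that converge smoothly to a metric $g$; this includes convergent families of links, by pull-back. Let $(A_n,a_n)$ be a Nahm pole solution for $g_n$. Assume one of the following:

- **(H1)** The metrics $g$ and $g_n$ have positive Ricci curvature, and each $|a_n|$ is bounded on $[1,\infty)\times Y$. No uniformity in $n$ is assumed.
- **(H2)** The sequence $\{|a_n|\}$ is bounded in $L^2$ on each compact subset of $X$.

No bound on instanton numbers is assumed.

Given $p\in L$ and $r>0$, the *rescaling at $(p,r)$* is the pull-back under multiplication by $r$ of the Fermi coordinates $(t,z,s)$ centered at $p$. Convergence means $C^\infty$ convergence on compact sets after gauge transformations.

Section 6 labels each scale-invariant limit by a colour $\mu$ and shows that the label determines the limit. This limit is denoted by $M_\mu$. It is the model of colour $\mu$ whenever that model has been constructed.

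**Theorem 1**: *There is a number $\Lambda$ such that $t|a_n|\le\Lambda$ on $(0,1]\times Y$ for all $n$. Under (H1), also $|a_n|\le\Lambda e^{-t/\Lambda}$ for $t\ge1$.*

*Let $\{p_n\}$ lie on a component of $L$ with colour $\lambda$, and let $r_n\to0$. Then the rescalings of $(A_n,a_n)$ at $(p_n,r_n)$ have a convergent subsequence. The limit is $\mathbb R$-invariant, and it is one of the following:*

- *A solution $M_\mu$ with $\mu\le\lambda$.*
- *An instanton. This is a solution whose rescalings tend to $M_{\mu_0}$ at small scales and to $M_{\mu_\infty}$ at large scales, with $\mu_\infty<\mu_0\le\lambda$.*

*In particular, the limit is $M_\lambda$ if $\lambda$ is minuscule.*

**Theorem 2**: *A subsequence of $\{(A_n,a_n)\}$ converges on $X$ to a solution $(A,a)$ with the following properties.*

- *As $t\to0$, the distances from $ta_n$ and from $ta$ to $\mathcal P$ tend to zero, uniformly in $n$ and on compact subsets of $Y-L$. The function $|F|^2+|\nabla^\perp a|^2$ is integrable near each point of $\{0\}\times(Y-L)$. The function $|\iota_{e_3}F|^2+|\nabla_3a|^2$ is integrable near $\{0\}\times L$.*
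- *Each $p\in L$ has a colour $\mu(p)$, no greater than the given colour $\lambda(p)$, such that the rescalings of $(A,a)$ at $(p,r)$ converge to $M_{\mu(p)}$ as $r\to0$.*
- *The bubbling set $\mathcal B=\{p:\mu(p)\ne\lambda(p)\}$ is closed. On compact subsets of $L-\mathcal B$, the rescalings of $(A_n,a_n)$ at $(p,r)$ converge to $M_{\lambda(p)}$ as $r\to0$, uniformly in $p$ and $n$.*
- *The set $\mathcal B$ is disjoint from every component with a minuscule colour.*

For example, Theorem 2 applies with $\mathcal B=\emptyset$ to every link in the round $S^3$, and to every isotopy of it, for $G=PU(n)$ with fundamental colours. These colours correspond to the $\mathfrak{sl}_n$ specializations of the HOMFLYPT polynomial. For the other colours, the theorem says that bubbling of instantons along $L$ is the only possible loss of compactness at the boundary.

In rank one, the limits in Theorem 1 obey CONSTRAINT SET 2 of [T2]. This follows from Propositions 3.2 and 3.3.

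Three things are not proved here.

- The limit is shown to have the leading order asymptotics and the finite energies stated in Theorem 2. It is not shown to have the rates in (1.2).
- For colours that are not minuscule, it is not decided whether $\mathcal B$ can be non-empty.
- Nothing is said about transversality, orientations or the value of the count.

### d) The rest of this paper

2. Bilinear identities.
3. The Nahm pole away from the link.
4. An inequality along the link.
5. The bound on $t|a|$.
6. The $\mathbb R$-invariant solutions.
7. Proofs of Theorems 1 and 2.

The main new tool is the inequality in Proposition 4.1. The identity for $h_{33}$ in Lemma 2.1 is a pointwise form of the Weitzenböck formula in [MW2]. The trace identity (2.5) is close to those in [MW1, T1], and the use of $\langle a\otimes a\rangle$ follows [T1]. The gradient flow in Lemma 3.1 is Kronheimer's [Kr]. Section 6 uses the holomorphic data of [GW, HM1, HM2], Donaldson's comparison of metrics [Do], and the affine Grassmannian picture of monopole bubbling in [KW].

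### e) Conventions

The number $c_0>1$ and the implicit constants in $O(\cdot)$ depend only on $G$, on the colours, and on bounds for the local geometry of $(Y,L)$. The same is true of a small radius $r_0$. These numbers can be kept fixed when the metric is rescaled by large factors.

The function $\beta$ is smooth and non-increasing, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. The Laplacian $\Delta$ is the sum of the second derivatives. Finally, $q(a)=\langle a_1,[a_2,a_3]\rangle$, so that $N$ is the gradient of $q$.

## 2. Bilinear identities

### a) Interior estimates

The equations (1.1) imply that

$$\tfrac12\Delta|a|^2=|\nabla a|^2+2|N|^2+\mathrm{Ric}(a,a). \tag{2.1}$$

Thus $\Delta|a|\ge\kappa|a|$ if $\mathrm{Ric}\ge\kappa$. Consider a ball in $X$ of radius $r\le r_0$. On the concentric ball of half the radius, both $r^2\sup|a|^2$ and the integral of $|\nabla a|^2+|N|^2+|F|^2$ are at most $c_0r^{-2}$ times the integral of $|a|^2$ over the whole ball.

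Uhlenbeck's theorem [U] therefore applies on balls where $r|a|$ is small. It follows that a local bound on $|a|$ bounds all covariant derivatives of $a$ and $F$, and gives subsequential convergence. This is Proposition 2.1 of [T1], whose proof works for any compact group.

### b) The identities

Introduce the tensors

$$\mathcal G_{ij}=\langle a_i,a_j\rangle-\nu t^{-2}g_{ij},\quad S_{ij}=\langle B_i,a_j\rangle,\quad Z_{ijk}=\langle\nabla_ia_j,a_k\rangle,\quad Q=q(a)-\nu t^{-3}.$$

Set $\mathfrak m=\operatorname{tr}S$ and

$$J_i=\varepsilon_{ijk}\langle E_j,a_k\rangle=\nabla_k\mathcal G_{ki}-\tfrac12\nabla_i\operatorname{tr}\mathcal G.$$

The middle equation in (1.1) gives

$$S_{(ij)}=\tfrac12\partial_t\mathcal G_{ij}+Qg_{ij}. \tag{2.2}$$

Define a quadratic form on $TX$ by

$$h(w,w)=|\iota_wF|^2+|\nabla_wa|^2-3\nu t^{-4}dt(w)^2.$$

Its trace along $Y$ is $e=|E|^2+2|B|^2+|\nabla^\perp a|^2$.

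**Lemma 2.1**: *Set $\Sigma_{ij}=\mathfrak mg_{ij}-S_{(ij)}+\nu t^{-1}\mathrm{Ric}_{ij}$ and $C_{kij}=Z_{ikj}+Z_{jki}-Z_{k(ij)}-g_{ij}J_k$. Then*

$$\begin{aligned}h_{tt}&=\partial_t(\mathfrak m-Q)-\nabla_iJ_i,\\ h_{ti}&=\nabla_kS_{ki}-\nabla_iQ,\\ h_{ij}&=\partial_t\Sigma_{ij}+\nabla_kC_{kij}-\mathrm{Ric}_{k(i}\mathcal G_{j)k}.\end{aligned}\tag{2.3}$$

***Proof of Lemma 2.1***: The Bianchi identities are $\nabla_tB=*d_AE$ and $\nabla_kB_k=0$. The first gives $\partial_t\mathfrak m=\langle B-N,B\rangle+|E|^2+\nabla_iJ_i$. Since $\partial_tq=\langle N,B-N\rangle$, the top line follows.

The middle line follows from $\varepsilon_{ijk}E_j=\nabla_ka_i-\nabla_ia_k$ and $\nabla_iq=\langle N_k,\nabla_ia_k\rangle$.

For the last line it is enough to compute $h_{33}$ in a frame that is parallel at the given point. With $l$ summed over $\{1,2\}$,

$$\partial_tS_{ll}-\nabla_k\big(\varepsilon_{kjl}\langle E_j,a_l\rangle\big)=|E_3|^2+|B_l|^2+|\nabla_3a_l|^2-\langle B_l,N_l\rangle-\langle\nabla_la_3,\nabla_3a_l\rangle,$$

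$$\nabla_k\langle a_3,\nabla_3a_k\rangle=|\nabla_3a_3|^2+\langle B_l,N_l\rangle+\langle\nabla_la_3,\nabla_3a_l\rangle+\mathrm{Ric}_{3k}\langle a_3,a_k\rangle .$$

Add these, and note that $C_{k33}=\langle a_3,\nabla_3a_k\rangle-\varepsilon_{kjl}\langle E_j,a_l\rangle$. ∎

### c) Integrated forms

A *test tensor* is a smooth symmetric tensor $W$ on $[0,\infty)\times Y$ with compact support disjoint from $\{0\}\times L$. The components $W^{ij}$ and $W^{tt}$ are required to be even in $t$, the components $W^{ti}$ to be odd, and $W^{tt}$ to vanish at $t=0$.

Consider a Nahm pole solution near a boundary point off $L$. The tensor $\Sigma$ vanishes for the reference pair, so (1.2) gives $\Sigma=O(t^\theta)$. Likewise $\mathcal G$, $Z$ and $tQ$ are $O(t^{\theta-1})$. Thus integration by parts produces no boundary terms, and

$$\begin{aligned}\int W\!\cdot h=-\int\Big(&\partial_tW^{ij}\Sigma_{ij}+\nabla_kW^{ij}C_{kij}+2\nabla_kW^{ti}S_{ki}-2\nabla_iW^{ti}Q\\&+\partial_tW^{tt}(\mathfrak m-Q)-\nabla_iW^{tt}J_i+W^{ij}\mathrm{Ric}_{ki}\mathcal G_{jk}\Big).\end{aligned}\tag{2.4}$$

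Taking $W$ to be a function $\psi$ times the metric of $Y$ gives

$$\int\psi e=\int\Big(-\partial_t\psi\,(2\mathfrak m+\nu t^{-1}\mathrm{Scal})+\Delta^\perp\psi\operatorname{tr}\mathcal G-(\nabla_i\nabla_j\psi+\psi\mathrm{Ric}_{ij})\mathcal G_{ij}\Big). \tag{2.5}$$

The trace of (2.2) also gives, for functions $\tau$ supported off $\{0\}\times L$,

$$3\int\tau\,tQ=\int\big(\tau\,t\mathfrak m+\tfrac12\partial_t(t\tau)\operatorname{tr}\mathcal G\big). \tag{2.6}$$

## 3. The Nahm pole away from the link

Section 5 needs estimates that are quadratic in $\sup t|a|$ and assume no smallness. This section supplies them.

### a) Nahm's equation with a forcing term

In a gauge that is parallel along a line $(0,T]\times\{y\}$, the middle equation in (1.1) is the ODE in the next lemma.

**Lemma 3.1**: *Suppose that $a:(0,T]\to\mathfrak g^3$ obeys $\dot a+N(a)=B$ with $B\in L^2$, and that $ta\to\rho\in\mathcal P$ as $t\to0$.*

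1. *Given $\Lambda$ and $\varepsilon$, there is $\delta>0$ with the following property. If $t|a|\le\Lambda$ and $\int_{t/2}^ts|B|\,ds\le\delta$ for all $t\le T$, then $\operatorname{dist}(ta,\mathcal P)\le\varepsilon$ for $t\le\delta T$.*
2. *$|a-\rho/t|\le c_0K$, where $K=T^{-1}+|a(T)|+\int_0^T|B|$.*
3. *$T^{1/2}\|\mathcal G\|_{L^2(0,T)}\le c_0\big(T^{-1}+T|a(T)|^2+T^2\int_0^T|B|^2\big)$.*

***Proof of Lemma 3.1***: The proof has four parts.

*Part 1*: Set $\tau=\ln t$ and $b=ta$. Then

$$\tfrac{d}{d\tau}b=\nabla\Phi(b)+t^2B,\qquad\Phi=\tfrac12|b|^2-q(b).$$

The critical points of $\Phi$ are the homomorphisms $\mathfrak{su}(2)\to\mathfrak g$. They form finitely many orbits, and $\Phi=\frac16|b|^2$ on them. The labels of a weighted Dynkin diagram are at most 2, and they all equal 2 only in the principal case. So $\mathcal P$ carries the largest critical value.

Suppose that Item 1 fails for some small $\varepsilon$. Translate $\tau$ to the first time that the distance equals $\varepsilon$, and take a limit as $\delta\to0$. The result is a bounded, non-constant gradient trajectory on $\mathbb R$ that starts from $\mathcal P$. It must end at a larger critical value, which is impossible.

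*Part 2*: This part proves that $|a|\le c_0(t^{-1}+K)$. If not, take a sequence of counterexamples. Let $t_0$ maximize $|a|/(t^{-1}+K)$ and set $k=|a(t_0)|$. Then $kt_0\to\infty$ and $k/K\to\infty$, and $|a|\le2k$ on $[t_0/2,T]$.

The functions $k^{-1}a(t_0+s/k)$ subconverge to a non-zero, bounded solution of $\dot a=-N$. Its domain is all of $\mathbb R$, because it would vanish at a finite right endpoint. The only critical value of $q$ is zero, so the limit is a constant commuting triple.

After a rotation of the frame, the limit $\varphi$ is therefore non-zero and semisimple. Hence $|\operatorname{tr}(\operatorname{ad}\varphi)^j|\ge k^j/c$ at $t_0$, for some $j$ and some fixed $c$. On the other hand,

$$\dot\varphi=i[a_3,\varphi]+B_1-iB_2, \tag{3.1}$$

and the commutator does not change the trace. Integrating from $T$ shows that the trace at $t_0$ is $O(K^j+k^{j-1}K)$. This is a contradiction.

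*Part 3*: By Parts 1 and 2, $b$ is as close as desired to $\mathcal P$ for $t\le t_1=(c_0K)^{-1}$. Item 2 for $t\ge t_1$ follows from Part 2.

Decompose $\mathfrak g$ under $\rho$ into summands of spin $j$; here $j\ge1$ because $\rho$ is principal. On the corresponding part of $\mathfrak g^3$, the Hessian of $\Phi$ has eigenvalues $j+1$, $0$ and $-j$. Its kernel is the tangent space to $\mathcal P$.

Write $b=\mathrm{Ad}(\mathsf g)(\rho+w)$ with $w$ normal to $\mathcal P$. Then $w$ obeys the linearized equation up to an error $O(|w|^2+t^2|B|)$, and $|d\mathsf g/d\tau|$ has this same size. Variation of constants, with the small quadratic term absorbed, gives

$$|w(t)|\le c_0\Big((t/t_1)^{3/2}+\int_0^ts|B|\,ds+\int_t^{t_1}(t/s)^{3/2}s|B|\,ds\Big)\le c_0tK.$$

Integrating the equation for $\mathsf g$ then gives $|b-\rho|\le c_0tK$. This is Item 2.

*Part 4*: Let $y$ be the symmetric part of the matrix $\langle\rho_i,a_j-\rho_j/t\rangle$, and let $y^0$ be its traceless part. Then $\mathcal G=2y/t+O(K^2)$. The equation for $a$ gives

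$$\tfrac{d}{dt}(y^0/t)=t^{-1}O(|B|+K^2),\qquad\tfrac{d}{dt}(t^2\operatorname{tr}y)=t^2\,O(|B|+K^2).$$

Integrate the first from $T$ and the second from $0$ to obtain

$$|\mathcal G|\le c_0\Big(K^2\big(1+\ln\tfrac Tt\big)+\int_t^T|B|\tfrac{ds}s+t^{-3}\int_0^ts^2|B|\,ds\Big).$$

Item 3 follows from Hardy's inequalities. ∎

### b) Estimates on cells

A *cell of size $r\le r_0$* is the intersection with $X$ of a ball of radius $r$, centered where $0\le t\le100r$, whose tenfold enlargement misses $\{0\}\times L$. The hypothesis $t|a|\le\Lambda$ refers to this enlargement, and $\Lambda\ge1$ throughout.

**Proposition 3.2**: *Let $(A,a)$ be a Nahm pole solution with $t|a|\le\Lambda$, and let $\mathcal C$ be a cell of size $r$.*

1. *$\int_{\mathcal C}e\le c_0\Lambda^2$.*
2. *The integral of $|\mathcal G|+t|S|$ over $\mathcal C$ is at most $c_0\Lambda^2r^2$. Its integral over the part where $t<\delta r$ is at most $c_0\delta^{1/2}\Lambda^2r^2$.*
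3. *Let $\tau$ be a tensor supported in $\mathcal C$, possibly non-zero at $t=0$, with $|\tau|+r|\nabla\tau|\le1$. Then $|\int\tau\cdot Z|\le c_0\Lambda^2r$. Moreover, $\int\tau\cdot Z$ is the integral of a local expression in $\tau$ and $(A,a)$ whose $L^1$ norm where $t<\delta r$ is at most $c_0\delta^{1/2}\Lambda^3r$.*

By (2.6), Item 2 also controls integrals against $tQ$.

***Proof of Proposition 3.2***: Rescale so that $r=1$. If the center has $t\ge2$, use Section 2a. Otherwise, let $\mathcal E(s)$ be the integral of $e$ over the product of $(0,s)$ with the ball of radius $s$ in $Y$ below the center. It is finite by (1.2).

*Part 1*: Given $4\le s<s+\sigma\le5$, use (2.5) with a cut-off $\psi$ between these two sizes, chosen so that $|\nabla^2\psi|+t^{-1}|\partial_t\psi|\le c_0\sigma^{-2}$. Note that $t|S|\le\Lambda|B|$. Bound $\mathcal G$ by Item 3 of Lemma 3.1 for $t\le T$, and by $c_0\Lambda^2t^{-2}$ for $t\ge T$. The result is

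$$\mathcal E(s)\le c_0\sigma^{-2}\big(\Lambda\,\mathcal E(s+\sigma)^{1/2}+\Lambda^2T^{-1}+T^2\mathcal E(s+\sigma)\big).$$

Take $T=\sigma/c_0$ to get $\mathcal E(s)\le\frac12\mathcal E(s+\sigma)+c_0\Lambda^2\sigma^{-4}$. Iterating with slowly decreasing geometric steps gives $\mathcal E(4)\le c_0\Lambda^2$. This is Item 1.

Item 2 now follows from Lemma 3.1 with $T=4$ and the Cauchy–Schwarz inequality. Note also that the $T=4$ version of $K$, viewed as a function on $Y$, has $\|K\|_{L^2}\le c_0\Lambda$.

*Part 2*: Set $\varrho=tN-a$. Item 2 of Lemma 3.1 and the bound $t|a|\le\Lambda$ give $|\varrho|\le c_0\Lambda K$. So the $L^2$ norm of $\varrho$ where $t<\delta$ is at most $c_0\delta^{1/2}\Lambda^2$.

Where $t>\Lambda^{-2}$, Section 2a bounds $\int t^2|N|^2$ by $c_0$ times the integral of $|a|^2$ over $t>\frac12\Lambda^{-2}$. The latter is at most $c_0\Lambda^2$, because $|a|\le c_0(t^{-1}+K)$. Together these bounds give $\|\varrho\|_{L^2(\mathcal C)}\le c_0\Lambda$.

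*Part 3*: Write $Z_{ijk}=\frac12\nabla_i\mathcal G_{jk}+\varepsilon_{jkl}\zeta_{il}$. Since $Z_{iik}=0$, the skew part of $\zeta$ is a combination of components of $\nabla\mathcal G$. For the symmetric part, differentiate $Z$:

$$\partial_tZ_{ijk}=\varepsilon_{jkl}\langle E_i,N_l\rangle+\nabla_i(S_{jk}-Qg_{jk})+\langle\nabla_ia_j,B_k-N_k\rangle-\langle\nabla_ia_k,B_j-N_j\rangle.$$

Take the part that is skew in $j$ and $k$. Substitute $tN=a+\varrho$ and

$$\langle E_i,a_l\rangle=\tfrac12(\operatorname{curl}\mathcal G)_{il}+g_{il}\operatorname{tr}\zeta-\zeta_{li}.$$

This gives

$$\zeta+\zeta^T-(\operatorname{tr}\zeta)g=-\partial_t(t\zeta)+\tfrac12\operatorname{curl}\mathcal G+t\nabla^\perp\!*S+O\big(|\nabla^\perp a|(t|B|+|\varrho|)\big),$$

where $\nabla^\perp\!*S$ denotes a linear combination of components of $\nabla^\perp S$. The left side is an invertible linear function of the symmetric part of $\zeta$.

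Pair with a tensor and move the derivatives onto it. This writes $\int\tau\cdot Z$ as the integral of an expression bounded by

$$c_0\big(|\mathcal G|+\Lambda e^{1/2}+te+|\varrho|e^{1/2}\big).$$

Item 3 follows from Parts 1 and 2. ∎

### c) Uniform approach to the pole

**Proposition 3.3**: *Given $\Lambda$, there is a function $\varpi$ with limit zero at zero and the following property. Suppose that a Nahm pole solution obeys $t|a|\le\Lambda$ for $t\le1$, and let $d$ be the minimum of 1 and the distance in $Y$ to $L$. Then, for $t\le\frac12$,*

$$\operatorname{dist}(ta,\mathcal P)+t^2(|F|+|\nabla^\perp a|)\le\varpi(t/d). \tag{3.2}$$

***Proof of Proposition 3.3***: Let $\mathcal E(r)$ be the integral of $e$ over the half ball of radius $r\le d/c_0$ about a boundary point. Use (2.5) with $\psi=\beta(\mathrm{dist}/r)$.

Where $t<\delta r$, bound the $\nabla^2\psi$ terms by Item 2 of Proposition 3.2. Where $t>\delta r$, move one derivative along $Y$ onto $\mathcal G$. This gives

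$$\mathcal E(r/2)\le c_0\Lambda^2\Big(\delta^{1/2}+r^2+\delta^{-1/2}\big(\mathcal E(r)-\mathcal E(r/2)\big)^{1/2}\Big).$$

Among any $k$ consecutive dyadic radii, one has $\mathcal E(r)-\mathcal E(r/2)\le c_0\Lambda^2/k$. Since $\mathcal E$ is monotone, $\mathcal E(r)\to0$ uniformly as $r/d\to0$.

The interior derivative bounds now make $t^2(|F|+|\nabla^\perp a|)$ uniformly small when $t/d$ is small. Item 1 of Lemma 3.1 finishes the proof. ∎

## 4. An inequality along the link

Work near a component of $L$, and let $\xi=x\nabla x$. Set

$$\eta=(\iota_{e_3}F,\ \nabla_3a),\qquad V=(\iota_\xi F,\ \nabla_\xi a+a).$$

These measure the failure of translation invariance and of scale invariance. Note that

$$|\eta|^2=h_{33},\qquad|V|^2=h(\xi,\xi)+\xi\cdot\nabla\operatorname{tr}\mathcal G+\operatorname{tr}\mathcal G.$$

Fix $0<R\le\ell\le r_0$ and choose two functions.

- The function $\chi(s)\ge0$ is supported in an arc of length $\ell$ and obeys $|\chi^{(k)}|\le c_0\ell^{-k}$ for $k\le4$.
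- The function $f(x)\ge0$ vanishes near $0$ and for $x\ge R$, and obeys $|f^{(k)}|\le c_0x^{-k}$ for $k\le4$.

Set $\alpha(x)=\int_x^\infty f$ and

$$\mathcal K_f=\tfrac12(xf''+2f')\operatorname{tr}\mathcal G-\tfrac12f'(\mathcal G_{11}+\mathcal G_{22})-\frac{f''}{2x}\mathcal G(z,z)-2f'\,tQ. \tag{4.1}$$

**Proposition 4.1**: *A Nahm pole solution with $t|a|\le\Lambda$ near $L$ obeys*

$$\int\chi\Big(\tfrac12\alpha|\eta|^2+\frac fx|V|^2\Big)\le\int\chi\mathcal K_f+\mathcal X+c_0\Lambda^2\ell R. \tag{4.2}$$

*Here $\mathcal X$ is a sum of integrals of $\chi'$ or $\chi''$ times contractions of $\mathcal G$, $tS$ or $Z$ with certain tensors. These tensors depend only on $f$ and the geometry, and they are independent of $s$ when the geometry is Euclidean. The range $\sigma/2\le x\le\sigma$ contributes $O(\Lambda^2\sigma)$ to $\mathcal X$. In particular, $|\mathcal X|\le c_0\Lambda^2R$.*

***Proof of Proposition 4.1***: The range $\sigma/2\le x\le\sigma$ over the support of $\chi$ is covered by $O(\ell/\sigma)$ cells of size comparable to $\sigma$. Proposition 3.2 therefore gives the following rule for coefficients that are $O(1)$ and have derivative $O(1/\sigma)$.

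> (4.3) On this range, a term with $\mathcal G$, $tS$ or $tQ$ integrates to $O(\Lambda^2\ell\sigma)$. A term with $Z$ integrates to $O(\Lambda^2\ell)$. The integral of $e$ is $O(\Lambda^2\ell/\sigma)$.

Define $\Psi(x)$ by $\nabla\Psi=\alpha\xi$. With $g_X$ the metric on $X$, set

$$W=\alpha g_X-\nabla^2\Psi=\alpha\Pi+\frac fx\,\xi\otimes\xi,\qquad\Pi=g_X-\nabla\xi.$$

The proof applies (2.4) to a cut-off version of $\chi W$. It has four parts.

*Part 1*: Suppose first that the geometry is Euclidean. Write $D=\Delta^\perp$ and $w=\alpha-\Psi_{tt}$, and let subscripts on functions denote derivatives. Up to divergences, (2.3) gives

$$\begin{aligned}\alpha h_{ii}&\simeq-2\alpha_t\mathfrak m+D\alpha\operatorname{tr}\mathcal G-\alpha_{ij}\mathcal G_{ij},\\ \Psi_{ij}h_{ij}&\simeq-D\Psi_t\,\mathfrak m+\Psi_{tij}S_{ij}-\tfrac12D\Psi_{ij}\mathcal G_{ij}+\tfrac12D^2\Psi\operatorname{tr}\mathcal G,\\ 2\Psi_{ti}h_{ti}&\simeq-2\Psi_{tij}S_{ij}+2D\Psi_t\,Q,\\ wh_{tt}&\simeq-w_t(\mathfrak m-Q)-w_{ij}\mathcal G_{ij}+\tfrac12Dw\operatorname{tr}\mathcal G.\end{aligned}$$

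The tensor $Z$ drops out of the second line because $\Psi_{ijk}$ is totally symmetric. Add the first and fourth lines, subtract the other two, and eliminate $S$ and $\mathfrak m$ using (2.2). With $\omega=4\alpha-\Delta\Psi=\alpha+xf$, the result is

$$W\cdot h\simeq\tfrac12\Delta(\omega-\alpha)\operatorname{tr}\mathcal G-\tfrac12\omega_{ij}\mathcal G_{ij}-2\omega_tQ .$$

Meanwhile,

$$\frac fx\big(\xi\cdot\nabla\operatorname{tr}\mathcal G+\operatorname{tr}\mathcal G\big)\simeq-\Big(f'+\frac fx\Big)\operatorname{tr}\mathcal G.$$

Since $\omega'=xf'$ and $\Pi=e_3\otimes e_3$, these add to give

$$\alpha|\eta|^2+\frac fx|V|^2\simeq\mathcal K_f.$$

*Part 2*: For general geometry, $\Pi$ is smooth and has only components along $Y$. The Jacobi equation gives

$$\Pi=(1+O(|z|))\,e_3\otimes e_3+O(|z|^2).$$

Thus $\alpha\Pi\cdot h\ge\frac12\alpha|\eta|^2-c_0x^2e$.

The computation in Part 1 acquires extra terms from three sources: commuting derivatives of $\Psi$, the Ricci terms in (2.3), and the deviation of $\nabla\xi$ from its Euclidean value. The extra terms are of three kinds:

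- $\mathcal G$, $tS$ or $tQ$ with an $O(1)$ coefficient.
- $Z$ with an $O(x)$ coefficient, which is curvature times $\nabla\Psi$.
- A function of size $O(1/x)$.

By (4.3), these terms and $x^2e$ have total integral $O(\Lambda^2\ell R)$.

*Part 3*: Set $\beta_\varepsilon=\beta(x/\varepsilon)$, with $\varepsilon$ so small that $f=0$ on its support. Then $\chi(1-\beta_\varepsilon)W$ is a test tensor. It remains to account for the derivatives that fall on $\chi$ and on $\beta_\varepsilon$.

Derivatives that fall on $\chi$ define $\mathcal X$. Note that $\xi\cdot\nabla\chi=0$. With one exception, these terms are $\chi'$ times either $O(1)\mathcal G$, or $O(1)tS$, or $O(x)Z$. So (4.3) gives the asserted bound for them.

The exception is $\chi'\alpha C_{333}$. Since $C_{333}=\frac12\nabla_3\mathcal G_{33}-J_3$, one more integration by parts puts it in the required form. This also produces a term $\alpha(0)\int\chi'\,\nabla\beta_\varepsilon*\mathcal G$. By (1.2), that term tends as $\varepsilon\to0$ to a constant determined by the model times $\int\chi'ds$, which is zero.

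Derivatives that fall on $\beta_\varepsilon$ give two more terms. One is $\alpha(0)\int\chi\nabla\beta_\varepsilon*\nabla\Pi*\mathcal G$, which is $O(\Lambda^2\ell R)$ by (4.3). The other is

$$\alpha(0)\int\chi\,\Pi^{ij}\big(\partial_t\beta_\varepsilon\Sigma_{ij}+\nabla_k\beta_\varepsilon C_{kij}\big).$$

Replacing $\Pi$ here by $e_3\otimes e_3$ costs $O(\Lambda^2\ell R)$, again by (4.3), and the Ricci term in $\Sigma$ contributes $o(1)$. What is left is $\alpha(0)\int\chi\,\Gamma(a,\eta)$, where

$$\begin{aligned}\Gamma(a,\eta)={}&\partial_t\beta_\varepsilon\big(\langle a_1,B_1\rangle+\langle a_2,B_2\rangle\big)+\nabla_1\beta_\varepsilon\big(\langle a_3,\nabla_3a_1\rangle+\langle a_2,E_3\rangle\big)\\&+\nabla_2\beta_\varepsilon\big(\langle a_3,\nabla_3a_2\rangle-\langle a_1,E_3\rangle\big).\end{aligned}$$

*Part 4*: This part proves that $\limsup_{\varepsilon\to0}|\int\chi\Gamma(a,\eta)|\le c_0\int\chi\,ds$. Inequality (4.2) then follows by letting $\varepsilon\to0$. A partition of unity reduces the claim to a single chart of Definition 1.1.

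The reference pair obeys

$$|a^0|\le c_0/t,\qquad|\nabla_3a^0|+|E^0_3|\le c_0t/x^2,\qquad|B^0_1|+|B_2^0|\le c_0/x.$$

Since $|\partial_t\beta_\varepsilon|\le c_0t/\varepsilon^2$, the reference pair contributes at most $c_0\int\chi\,ds$.

In the rest of this part the constants may depend on the solution. By (1.2), $|\eta|=O(x^{\gamma-2})$. So $\Gamma(v,\eta)$ contributes $O(\varepsilon^{2\gamma-1})$. The part of $\eta$ that is quadratic in $(b_t,b,v)$ contributes the same order. Both tend to zero because $\gamma>\frac12$.

There remains $\Gamma(a^0,\eta^1)$, where $\eta^1$ is the part of $\eta$ that is linear in $(b_t,b,v)$. The terms that contain $\nabla_3$ of $(b_t,b,v)$ are $O(\varepsilon^\gamma)$ after integrating by parts along $e_3$. The other terms involve only $b_3$, through $\nabla_tb_3$, $\nabla_1b_3$, $\nabla_2b_3$ and $[b_3,a^0]$.

Integrate those by parts. The second derivatives of $\beta_\varepsilon$ cancel. Up to $O(\varepsilon^\gamma)$, what is left is the integral of $\chi b_3$ against

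$$\partial_t\beta_\varepsilon(\nabla_1a^0_2-\nabla_2a^0_1)-\nabla_1\beta_\varepsilon(\nabla_ta_2^0+N_2^0)+\nabla_2\beta_\varepsilon(\nabla_ta_1^0+N_1^0).$$

All three brackets vanish for the model, because it is an $\mathbb R$-invariant solution. So they are $O(1/x)$ for the reference pair, and this last term is also $O(\varepsilon^\gamma)$. ∎

Take $R=\ell=r_0$ and let $f$ be a bump function on $[R/2,R]$. Then (4.2) and (4.3) give the following bound for each arc $I\subset L$ of length $r_0$:

$$\int_{x\le r_0/2,\ s\in I}|\eta|^2\le c_0\Lambda^2. \tag{4.4}$$

## 5. The bound on $t|a|$

**Proposition 5.1**: *Under (H1) or (H2), the numbers $\sup_{t\le1}t|a_n|$ are bounded. Under (H1), the exponential bound in Theorem 1 also holds.*

***Proof of Proposition 5.1***: The idea is that if the bound fails, then $|a_n|$ has a non-zero normalized limit whose reflection across $t=0$ is subharmonic everywhere, including along $L$. The proof has five parts.

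*Part 1*: Under (H2), let $\Lambda_n$ be the supremum of $t|a_n|$ over $t\le1$. Under (H1), let it be the supremum over all of $X$. In the latter case, (2.1) and the maximum principle give

$$|a_n|\le\Lambda_ne^{-\sqrt\kappa(t-1)}\quad\text{for }t\ge1,$$

with $\kappa>0$ a lower bound for the Ricci curvatures. So in both cases it suffices to bound $\Lambda_n$.

Suppose that $\Lambda_n\to\infty$, and choose points $(t_n,y_n)$ where $t|a_n|\ge\Lambda_n/2$. After passing to a subsequence there are two cases.

- If $t_n\to0$, rescale so that $t_n=1$. The limit space is the Euclidean half space, and the link converges to a line or disappears. Set $\kappa=0$. This is the only case under (H2), by Section 2a.
- Otherwise (H1) holds, and $t_n$ converges to a positive number. Do not rescale.

By Section 2a, a subsequence of $|a_n|/\Lambda_n$ converges in $L^2_{loc}$ to a function $u$ with $0\le u\le1/t$. This function is not identically zero, by the mean value inequality. Where $t>0$ it obeys

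$$\Delta u^2\ge2|\nabla u|^2+2\kappa u^2. \tag{5.1}$$

Item 2 of Proposition 3.2 shows that $\Lambda_n^{-2}\operatorname{tr}\mathcal G_n\to u^2$ in $L^1$ on each cell, up to the boundary.

It is also the case that

$$\Lambda_n^{-2}q(a_n)\to0\quad\text{in }L^1_{loc}\text{ where }t>0. \tag{5.2}$$

Indeed, the Łojasiewicz inequality and homogeneity give $|q|\le c_0|a|^{1-2\epsilon}|N|^{1+\epsilon}$ for some $\epsilon\in(0,\frac12]$. Meanwhile $N_n$ is $O(\Lambda_n)$ in $L^2_{loc}$.

*Part 2*: Extend $u$ evenly across $t=0$. This part proves that $\Delta u\ge\kappa u$ on the complement of the link.

Let $\Xi\ge0$ be an even test function supported off the link. Apply (2.5) to $\psi=\Xi(0,\cdot)\beta(t/\delta)$. Use $e\ge0$, the identity $2\mathfrak m=\partial_t|a|^2+6q$, and (5.2). Dividing by $\Lambda_n^2$ and passing to the limit gives

$$\int\psi_{tt}\,u^2\ge-C\delta^{1/2},$$

with $C$ independent of $\delta$.

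Now pair (5.1) with $\Xi\cdot(1-\beta(t/\delta))$ and let $\delta\to0$. Apart from $-\int\psi_{tt}u^2$, the errors are bounded by multiples of $\int_{t<\delta}u^2$, because $\Xi$ is even. Therefore (5.1) holds weakly across $t=0$.

In particular, $u$ is locally bounded and in $H^1_{loc}$ off the link. Testing (5.1) with $\Xi(u^2+\epsilon)^{-1/2}$ and letting $\epsilon\to0$ gives the claim.

*Part 3*: Fix $\chi$ as in Section 4, with $\ell=r_0$. Set

$$P(\sigma)=\limsup_n\ \frac1{\sigma\Lambda_n^2}\int_{\sigma/2\le x\le\sigma}\chi\,\big(|\mathcal G_{11}|+|\mathcal G_{12}|+|\mathcal G_{22}|\big).$$

This function is bounded, by (4.3). This part proves that $P(\sigma)\to0$ as $\sigma\to0$.

The region $t<\delta\sigma$ contributes $O(\delta^{1/2})$. On the rest, it suffices to show that $\sigma|\varphi|/\Lambda_n$ is small in measure, because it is bounded by $c_0/\delta$. A normal nilpotent element is zero, so

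$$|\varphi|\le c_0\Big(|N|^{1/2}+\sum_{j\le\dim\mathfrak g}|\operatorname{tr}(\operatorname{ad}\varphi)^j|^{1/j}\Big).$$

The term with $N$ disappears as $n\to\infty$, by Section 2a. For the traces, note that $B_1$ and $B_2$ in (3.1) are components of $\eta$. Integrating from $t=k\sigma$ gives

$$(\sigma/\Lambda_n)^j\,|\operatorname{tr}(\operatorname{ad}\varphi)^j|\le c_0\Big(k^{-j}+\delta^{1-j}\frac{\sigma}{\Lambda_n}\int_{\delta\sigma}^{k\sigma}|\eta|\,dt\Big).$$

By (4.4), the average of the last term is $O(\delta^{1-j}(k\sigma)^{1/2})$. Let $\sigma\to0$, then $k\to\infty$, and then $\delta\to0$.

*Part 4*: This part proves that $\Delta u\ge\kappa u$ across the link.

Fix a positive function $f_0$ that equals $1$ on $[0,1]$ and equals a constant times $1/x$ on $[2,\infty)$, with $xf_0''+2f_0'<0$ on $(1,2)$. The Newtonian potential of a spherical shell in $\mathbb R^3$ is such a function. Given $r\ll R$, set $f=f_0(x/r)\beta(x/R)$.

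Apply Proposition 4.1 to $f\cdot(1-\beta(x/\varepsilon))$. For fixed $n$, the part of the $\mathcal K$ integral where $x\le\varepsilon$ converges as $\varepsilon\to0$ to its value for the model, by (1.2). That value depends only on the colour and on $\int\chi\,ds$. Since the left side of (4.2) is non-negative,

$$0\le\int\chi\mathcal K_f+c_0(\Lambda_n^2R+1).$$

Divide by $\Lambda_n^2$ and let $n\to\infty$. The $tQ$ term in (4.1) disappears: use (5.2) where $t>\delta$, and use (2.6) with Item 2 of Proposition 3.2 where $t<\delta$.

The function $xf''+2f'$ is at most $-1/(c_0r)$ on $[\frac54r,\frac74r]$. It is non-positive except where $x\ge R/2$, and there it is $O(r/R^2)$. Also $|f'|+x|f''|\le c_0r/x^2$. Hence

$$\frac1r\int_{\frac54r\le x\le\frac74r}\chi u^2\le c_0\Big(\frac rR+\sum_\sigma\frac r\sigma P(\sigma)+R\Big),$$

where the sum is over dyadic $\sigma$ between $r$ and $2R$. Let $r\to0$ and then $R\to0$. By Part 3, the left side tends to zero as $r\to0$.

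Now cut off a test function near the link, using a function of $x$ whose derivative is supported in $[\frac54r,\frac74r]$. This changes its pairing with $\Delta u$ by at most a fixed multiple of

$$r^{-2}\int_{\frac54r\le x\le\frac74r}\chi u\ \le\ c_0\Big(r^{-1}\int_{\frac54r\le x\le\frac74r}\chi u^2\Big)^{1/2},$$

which tends to zero. The claim follows.

*Part 5*: In the Euclidean case, $u$ is subharmonic on $\mathbb R^4$. Item 2 of Proposition 3.2 bounds the integral of $u^2$ over balls of large radius $R$ by $c_0R^2$. The mean value inequality then gives $u=0$.

In the other case, $U(t)=\int_{\{t\}\times Y}u$ is non-negative, obeys $U''\ge\kappa U$ on $\mathbb R$, and tends to zero at $\pm\infty$. Again $u=0$.

Both cases contradict Part 1. ∎

## 6. The $\mathbb R$-invariant solutions

Fix $\Lambda$ and $\varpi$. Let $\mathcal T$ be the space of gauge classes of $\mathbb R$-invariant solutions that obey $t|a|\le\Lambda$ and obey (3.2) with $d=|z|$ for all $t>0$. This space is compact, by Section 2a. For $\varepsilon\in\mathbb C^*$, let $D_\varepsilon$ denote pull-back by $(t,z)\mapsto(|\varepsilon|t,\varepsilon z)$.

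**Proposition 6.1**: *The space $\mathcal T$ has finitely many scale-invariant elements. They are rotation invariant and are labeled by distinct colours, with the model of colour $\lambda$ having the label $\lambda$. Denote them by $M_\mu$.*

*If $\Theta\in\mathcal T$, then $D_\varepsilon\Theta$ converges to some $M_{\mu_0}$ as $\varepsilon\to0$ and to some $M_{\mu_\infty}$ as $\varepsilon\to\infty$. Moreover $\mu_\infty\le\mu_0$, with equality only if $\Theta=M_{\mu_0}$.*

***Proof of Proposition 6.1***: The plan is to embed $\mathcal T$ in the affine Grassmannian $\mathrm{Gr}=G_{\mathbb C}((z))/G_{\mathbb C}[[z]]$.

Fix a principal triple, and set $H=i\rho_3$ and $\mathfrak f=\rho_1-i\rho_2$, so that $[H,\mathfrak f]=-\mathfrak f$. Let $\mathfrak b_+$ be the sum of the non-negative eigenspaces of $\operatorname{ad}H$, and let $U$ be the opposite unipotent group. The proof has four parts.

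*Part 1*: The operators $\nabla_1+i\nabla_2$ and $\nabla_t-ia_3$ commute and annihilate $\varphi$. Transport by the second operator identifies the constant $t$ slices. This gives a holomorphic $G_{\mathbb C}$-bundle on $\mathbb C$ with a holomorphic section $\varphi$ of its adjoint bundle. The invariant polynomials of $\varphi$ are independent of $t$ and tend to zero as $t\to\infty$, so $\varphi$ is nilpotent.

Where $t/|z|$ is small, the principal triple nearest to $ta$ defines a Borel subalgebra $\mathfrak b^t$, the analog of $\mathfrak b_+$. By (1.1) and (3.2), this triple changes by $o(1)$ per unit of $\ln t$. Transport in the variable $\ln t$ is thus an $o(1)$ perturbation of the flow of $H$ on the flag manifold, for which $\mathfrak b_+$ is a linearly attracting fixed point.

It follows that for each $z\neq0$ there is a unique transport-invariant Borel subalgebra $\mathfrak b(z)$ whose distance from $\mathfrak b^t$ is $o(1)$ as $t/|z|\to0$. It is the limit as $t\to0$ of the transports of $\mathfrak b^t$. These estimates depend only on $\varpi$.

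*Part 2*: The $G_{\mathbb C}$-orbit of $(\mathfrak f,\mathfrak b_+)$ is free, and it is open in the product of the nilpotent cone with the flag manifold. So for each $z\ne0$ there is a unique frame in which $(\varphi,\mathfrak b)=(\mathfrak f,\mathfrak b_+)$. Call it the *canonical frame*. It is transport invariant.

The frame in which $(t\varphi,\mathfrak b)=(\mathfrak f,\mathfrak b_+)$ differs from the canonical frame by $t^{H}$. It is within $o(1)$ of a unitary frame as $t/|z|\to0$.

It follows that transport from a small $t$ to a fixed height contracts the flag manifold near $\mathfrak b$ by a factor $O(t)$. Meanwhile $|\bar\partial\mathfrak b^t|\le c_0t|\nabla^\perp a|=o(1/t)$. So the transports of $\mathfrak b^t$ have $\bar\partial$ tending to zero. Therefore $\mathfrak b$ and the canonical frame are holomorphic on $\mathbb C^*$.

Since $t|a|\le\Lambda$, transport from a height comparable to $|z|$ up to height 1 distorts norms by at most a fixed power of $|z|$. The canonical frame is thus meromorphic at $0$, with a pole of bounded order. Its transition function to a holomorphic frame near $0$ defines a point $\mathsf k(\Theta)=[\mathsf g(z)]\in\mathrm{Gr}$, with $\mathrm{Ad}(\mathsf g^{-1})\mathfrak f$ regular at $0$.

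The map $\mathsf k$ is continuous because the estimates are uniform. Its image lies in a finite dimensional projective subvariety. It sends the model of colour $\lambda$ to $z^\lambda$, and it obeys

$$\mathsf k(D_\varepsilon\Theta)=[\varepsilon^H\mathsf g(\varepsilon z)]. \tag{6.1}$$

*Part 3*: The map $\mathsf k$ is injective. Indeed, if two solutions have the same image, then matching their canonical frames extends across $z=0$. This gives an isomorphism $I$ of their complexified adjoint bundles that intertwines $\varphi$ and the two operators of Part 1.

The $\mathbb R$-invariant equations are a dimensional reduction of the Hermitian Yang–Mills equations. So the function $\sigma=\ln(|I|^2/\dim\mathfrak g)\ge0$ is subharmonic [Do, HM2].

By Part 2, $\sigma\to0$ as $t/|z|\to0$. Also $|\partial_t\sigma|\le c_0\Lambda/t$, so $\sigma\le C(1+\ln_+(t/|z|))$ for some $C$. The mean value inequality on balls of radius $t/2$ then shows that $\sigma$ is bounded.

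A bounded subharmonic function on a half space whose boundary limit is zero except at one point is non-positive. So $\sigma=0$ and $I$ is unitary.

*Part 4*: By the Iwasawa decomposition, $\mathsf k(\Theta)$ lies in a unique orbit $U((z))\,z^\mu$. The regularity of $\mathrm{Ad}(\mathsf g^{-1})\mathfrak f$ forces $\mu$ to be dominant. Points of this orbit are written uniquely as

$$\exp\Big(\sum_{\alpha>0}\ \sum_{j<-\langle\alpha,\mu\rangle}c_{\alpha,j}\,z^j\mathfrak f_{\alpha}\Big)z^\mu,$$

with $\mathfrak f_\alpha$ a root vector for the root $-\alpha$. The action (6.1) multiplies $c_{\alpha,j}$ by $\varepsilon^{\,j-\mathrm{height}(\alpha)}$. All of these exponents are negative, because $\mu$ is dominant.

So the only fixed point in the orbit is $z^\mu$, and $\mathsf k(D_\varepsilon\Theta)\to z^\mu$ as $\varepsilon\to\infty$. Set $\mu_\infty=\mu$.

The limit as $\varepsilon\to0$ exists because the action is algebraic on a projective variety. It is a fixed point in the compact set $\mathsf k(\mathcal T)$, so it is some $z^{\mu_0}$. The closure of $U((z))z^\mu$ is the union of the orbits $U((z))z^{\mu'}$ with $\mu'\ge\mu$ [MV, Section 3]. Hence $\mu_0\ge\mu$.

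If $\mu_0=\mu$, then the coordinates $c_{\alpha,j}$ converge as $\varepsilon\to0$, so they all vanish. The proposition follows because $\mathsf k$ is a homeomorphism onto its image. ∎

## 7. Proofs of Theorems 1 and 2

Fix $\Lambda$ from Proposition 5.1 and $\varpi$ from Proposition 3.3. By Section 2a, any sequence of rescalings at scales tending to zero has a convergent subsequence. The limit obeys $t|a|\le\Lambda$ and (3.2).

### a) The scaling limits are $\mathbb R$-invariant

**Lemma 7.1**: *The integral of $|\eta_n|^2$ over the half ball of radius $r$ about $p\in L$ tends to zero as $r\to0$, uniformly in $p$ and $n$.*

***Proof of Lemma 7.1***: Suppose instead that this integral is at least $\varepsilon>0$ for a sequence of solutions from the family, points $p_n$, and radii $r_n\to0$.

By (4.4), there are $R_n\to0$ and $k_n\to\infty$ with $R_n/k_n\ge r_n$ such that the integral of $|\eta_n|^2$ between the radii $R_n/k_n$ and $k_nR_n$ tends to zero. A subsequence of the rescalings at $(p_n,R_n)$ then converges to an element of $\mathcal T$. By Proposition 6.1, $R_n$ can be multiplied by a slowly increasing factor so that the limit is some $M_\mu$.

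Apply Proposition 4.1 with $\ell=R=R_n$. Take $\chi$ and $f$ to be rescalings of fixed bump functions, with $\chi=1$ near $p_n$ and $f$ supported in $[R/2,R]$. After division by $R_n$, the left side of (4.2) is at least $\varepsilon/c_0$, and the last term on the right tends to zero.

The other two terms converge to their values on $M_\mu$. This is because their contributions from near $t=0$ are uniformly small, by (2.6) and Proposition 3.2, and their contributions from near the link are uniformly small, by Proposition 4.1.

Both values are zero. The term $\mathcal X$ vanishes on $M_\mu$ because $\int\chi'ds=\int\chi''ds=0$. The term $\int\chi\mathcal K_f$ vanishes because $\mathcal G$ and $tQ$ are homogeneous of degree $-2$, so that it is a combination of $\int f'dx$ and $\int xf''dx$. This is a contradiction. ∎

Thus every limit of rescalings at scales tending to zero lies in $\mathcal T$. By a diagonal argument, the same is true for rescalings of any limit of the sequence $\{(A_n,a_n)\}$.

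### b) The colour does not increase with the scale

**Lemma 7.2**: *Let $\{\Theta_n\}$ be solutions, each a member or a limit of the given sequence. Let $p_n\in L$ and $r_n\le r_n'\to0$. Suppose that the rescalings of $\Theta_n$ at $(p_n,r_n)$ converge to $M_\mu$, and that those at $(p_n,r_n')$ converge to $M_{\mu'}$. Then $\mu'\le\mu$. If $\mu'=\mu$, then the rescalings at all intermediate scales converge uniformly to $M_\mu$.*

***Proof of Lemma 7.2***: Fix a metric for the topology of convergence. If the intermediate rescalings converge uniformly to $M_\mu$, then $\mu'=\mu$. It therefore suffices to show that $\mu'<\mu$ otherwise.

Pass to a subsequence, fix a small $\varepsilon$, and let $s_n\ge r_n$ be the first scale at which the distance from $M_\mu$ equals $\varepsilon$. Take $\varepsilon$ to be less than half the distance between any two scale-invariant elements of $\mathcal T$. Then $s_n/r_n\to\infty$.

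A subsequence of the rescalings at $s_n$ converges to some $\Theta\in\mathcal T$. This limit is not scale invariant, and $D_c\Theta$ is within $\varepsilon$ of $M_\mu$ for all $c\le1$. By Proposition 6.1, $\mu_0(\Theta)=\mu$ and $\mu_\infty(\Theta)<\mu$.

Since $\Theta$ is not scale invariant, $r_n'/s_n\to\infty$. So there are scales between $s_n$ and $r_n'$ at which the rescalings converge to $M_{\mu_\infty(\Theta)}$. Repeat the argument from those scales. The process stops because there are finitely many labels, and it gives $\mu'<\mu$. ∎

### c) Proof of Theorem 1

The bounds are Proposition 5.1. Section 7a shows that the limit $\Theta$ exists and lies in $\mathcal T$, so Proposition 6.1 applies to it.

Choose scales smaller than $r_n$ at which the rescalings converge to $M_{\mu_0(\Theta)}$. By (1.2), there are still smaller scales at which they converge to $M_\lambda$. Lemma 7.2 gives $\mu_0(\Theta)\le\lambda$. If $\lambda$ is minuscule, then $\mu_\infty=\mu_0=\lambda$, and so $\Theta=M_\lambda$. ∎

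### d) Proof of Theorem 2

Proposition 5.1 and Section 2a give a convergent subsequence. The first bullet follows from Propositions 3.2 and 3.3, from (4.4), and from Fatou's lemma.

Fix $p\in L$. By Section 7a and Proposition 6.1, the rescalings of $(A,a)$ at $p$ converge to some $M_\mu$ along some sequence of scales tending to zero. Apply Lemma 7.2 to the constant sequence $\Theta_n=(A,a)$ and to interlaced scales. This shows that $\mu=\mu(p)$ is unique, and that the rescalings converge to $M_{\mu(p)}$ as $r\to0$.

Let $p_n\to p$. If $r_n'\to0$ slowly enough, then the rescalings of $(A_n,a_n)$ at $(p_n,r_n')$ converge to $M_{\mu(p)}$. At sufficiently small scales they converge to $M_{\lambda(p)}$. Lemma 7.2 gives $\mu(p)\le\lambda(p)$, which proves the second and fourth bullets.

If $\mu(p)=\lambda(p)$, the same lemma gives convergence to $M_{\lambda(p)}$ at every sequence of scales tending to zero. For each fixed $n$, the convergence is uniform in $p$ by (1.2). This proves the uniformity in the third bullet.

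Finally, apply Lemma 7.2 to $(A,a)$ at points $p_n\to p$. It gives $\mu(p)\le\mu(p_n)\le\lambda(p)$ for large $n$. So the complement of $\mathcal B$ is open. ∎

## References

[D] P. Dimakis, *The extended Bogomolny equations on $\mathbb R^2\times\mathbb R^+$ I: Nilpotent Higgs field*, arXiv:2209.11101.

[Do] S. K. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992).

[GW] D. Gaiotto and E. Witten, *Knot invariants from four-dimensional gauge theory*, arXiv:1106.4789.

[H] S. He, *The expansions of the Nahm pole solutions to the Kapustin–Witten equations*, arXiv:1808.03886.

[HM1] S. He and R. Mazzeo, *The extended Bogomolny equations and generalized Nahm pole boundary condition*, Geom. Topol. 23 (2019).

[HM2] S. He and R. Mazzeo, *The extended Bogomolny equations with generalized Nahm pole boundary conditions, II*, arXiv:1806.06314.

[HM3] S. He and R. Mazzeo, *Classification of Nahm pole solutions of the Kapustin–Witten equations on $S^1\times\Sigma\times\mathbb R^+$*, arXiv:1901.00274.

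[KW] A. Kapustin and E. Witten, *Electric-magnetic duality and the geometric Langlands program*, arXiv:hep-th/0604151.

[Kr] P. B. Kronheimer, *Instantons and the geometry of the nilpotent variety*, J. Differential Geom. 32 (1990).

[LT] N. C. Leung and R. Takahashi, *Energy bound for Kapustin–Witten solutions on $S^3\times\mathbb R^+$*, arXiv:1801.04412.

[Mi] V. Mikhaylov, *On the solutions of generalized Bogomolny equations*, arXiv:1202.4848.

[MV] I. Mirković and K. Vilonen, *Geometric Langlands duality and representations of algebraic groups over commutative rings*, Ann. of Math. 166 (2007).

[MW1] R. Mazzeo and E. Witten, *The Nahm pole boundary condition*, arXiv:1311.3167.

[MW2] R. Mazzeo and E. Witten, *The KW equations and the Nahm pole boundary condition with knots*, arXiv:1712.00835.

[T1] C. H. Taubes, *Sequences of Nahm pole solutions to the SU(2) Kapustin–Witten equations*, arXiv:1805.02773.

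[T2] C. H. Taubes, *The $\mathbb R$-invariant solutions to the Kapustin–Witten equations on $(0,\infty)\times\mathbb R^2\times\mathbb R$ with generalized Nahm pole asymptotics*, arXiv:1903.03539.

[T3] C. H. Taubes, *The existence of instanton solutions to the $\mathbb R$-invariant Kapustin–Witten equations on $(0,\infty)\times\mathbb R^2\times\mathbb R$*, arXiv:2102.04290.

[U] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).

[W] E. Witten, *Fivebranes and knots*, Quantum Topol. 3 (2012).
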